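\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[hmargin=2.3cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\sH}{\mathsf H}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Nz}{\mathbb N}
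\newcommand{\Qz}{\mathbb Q}
\newcommand{\Tz}{\mathbb T}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\bd}{\partial\widehat{\mathcal E}}
\newcommand{\tr}{\mathsf t}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ve}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Typ}{Typ}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title[Comparison and pure infiniteness]{Comparison and pure infiniteness for algebraic actions and ample groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22A22, 37B05; Secondary 46L55, 20M18, 43A07.}

\begin{abstract}
Bruce and Li proved that the groupoid of a non-automorphic algebraic action is purely infinite if it is minimal. We remove minimality: The type semigroup of this groupoid, and of each closed reduction, is always almost unperforated, and we characterize pure infiniteness by an index condition on subgroups. We then consider the general question behind their theorem, whether a minimal ample groupoid without invariant measures is purely infinite. We prove almost unperforation for all amenable Hausdorff ample groupoids, again without minimality, and show that almost unperforation for all Cantor actions characterizes amenable groups. We prove that comparison passes upwards from commensurated subgroupoids with infinite orbits, which answers the question positively for all free actions of groups such as $\Fz_2\times\Fz_2$. Finally, we show that the answer is negative for free actions of $\Fz_2$, and hence for principal groupoids.
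\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
An algebraic action $\sigma\colon S\acts G$ is an action of a monoid on a group by injective endomorphisms. Bruce and Li \cite{BL} attach to it an ample groupoid $\cG_\sigma$, which they use to study ring C*-algebras and their relatives. Their central structural result \cite[Theorem~4.22]{BL} says that if some $\sigma_s$ is not surjective and $\cG_\sigma$ is minimal, then $\cG_\sigma$ is purely infinite in the sense of Matui \cite{Mat}. They present it as a positive instance of the following problem.

\begin{question}[{\cite[Question~4.21]{BL}}]\label{q:main}
Suppose that an ample groupoid with compact unit space is second countable, minimal and topologically free, and has no invariant probability measure. Is it purely infinite?
\end{question}

The answer is positive whenever the type semigroup is almost unperforated. For minimal groupoids, the latter property is equivalent to Kerr's dynamical comparison \cite{Kerr,ABBL}.

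There has been much progress in 2026. Glasner and Liu \cite{GL} proved comparison for zero-dimensional actions of amenable groups. Building on their method, Elek and Tim\'ar \cite{ET} answered Question~\ref{q:main} positively for principal amenable groupoids. Liu, Ma and Wu \cite[Theorem~B]{LMW} proved that $3a\le 2b$ implies $a\le b$ in the type semigroup of any amenable Hausdorff ample groupoid with compact unit space, and deduced almost unperforation in the minimal case. In the other direction, Boldrini and Prasad \cite{BP} constructed topologically free minimal Cantor actions of $\Fz_\infty$ without comparison, both with and without invariant measures. So Question~\ref{q:main} has a negative answer in general. Non-minimal actions of free groups without comparison go back to Ara and Exel \cite{AE}. For related results in measurable and Borel settings, see \cite{BBW}.

\subsection{Motivation}
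These results leave three gaps. First, many natural algebraic actions, such as shifts over free monoids, have non-minimal groupoids, and $\cG_\sigma$ need be neither amenable nor Hausdorff. One would like to decide pure infiniteness for all of them. Second, the groupoids $\cG_\sigma$ show that comparison can have algebraic causes unrelated to amenability, and one would like a general theorem of this kind. Third, the counterexamples in \cite{BP} are only shown to be topologically free, and the acting group is infinitely generated.

\subsection{Novelty}
For algebraic actions, we cut clopen sets into cosets with smaller cosets removed, much as in the model theory of modules \cite{Kub}, and we show that the removed parts can always be absorbed. As in \cite{BL}, the main tool is Neumann's covering lemma.

For amenable groupoids, we do not use the three-to-two method of \cite{GL}. Instead, we cancel all short cycles in a fractional matching, and then use amenability to choose an edge at each vertex of the resulting locally tree-like graph. Both steps have measurable ancestors, in \cite{BKS} and \cite{Ad}. We give continuous versions which allow for isotropy. Our converse combines Marks's games \cite{Marks}, in the form developed in \cite{BCG}, with random labellings of graphs in the spirit of Gromov \cite{Gro}.

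The results closest to our permanence theorem are Naryshkin's theorem that almost finiteness of a free action of an amenable group is inherited from an infinite normal subgroup \cite{Nar}, and a transfer lemma for minimal subgroupoids without invariant measures in \cite{GHK}. Our counterexamples start from those of \cite{BP} and follow their Baire category strategy. The new ingredients are a perturbation that removes all fixed points, and the use of a Vershik map to keep the action minimal with finitely many generators.

\subsection{Overview of results}
In \S~\ref{sec:alg}, we prove the following for every algebraic action (Theorem~\ref{thm:alg}).
\begin{itemize}
\item The type semigroup of $\cG_\sigma$, and of its reduction to any closed invariant set, is almost unperforated.
\item $\cG_\sigma$ is purely infinite if and only if no constructible subgroup is unimodular in the sense of Definition~\ref{def:uni}. There is a corresponding criterion for each reduction.
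\end{itemize}
The theorem of Bruce and Li is a special case (Corollary~\ref{cor:BL}). We then turn to general groupoids.
\begin{itemize}
\item Every amenable Hausdorff ample groupoid has an almost unperforated type semigroup (Theorem~\ref{thm:amen}). Conversely, every non-amenable countable group has a Cantor action for which this fails (Theorem~\ref{thm:converse}).
\item Comparison passes from a subgroupoid to the ambient groupoid, provided that the subgroupoid contains a commensurated subgroupoid with infinite orbits (Theorem~\ref{thm:comm}). Hence Question~\ref{q:main} has a positive answer for all actions of groups with an infinite amenable normal subgroup, and for free actions of many direct products (Corollary~\ref{cor:groups}).
\item The type semigroup of any minimal Cantor groupoid is that of a free minimal action of $\Fz_\infty$. Moreover, $\Fz_2$ has a free minimal Cantor action without invariant measures which is not purely infinite (Theorem~\ref{thm:free}).
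\end{itemize}
We do not determine exactly which groups have comparison for all their free minimal Cantor actions; see Question~\ref{q:open}.

\section{Preliminaries}

\subsection{Type semigroups}
All groupoids are ample, that is, \'etale with a locally compact, Hausdorff, zero-dimensional unit space $X$. The groupoid itself need not be Hausdorff. By a \emph{bisection} we always mean a compact open one. We write $Ux$ for the image of $x\in s(U)$ under the partial homeomorphism induced by $U$, and we put $\cG_x=s^{-1}(x)$ and $\cG^x=r^{-1}(x)$.

The \emph{type semigroup} $\Typ(\cG)$ is the quotient of $C_c(X,\Nz)$ by the congruence generated by $1_{s(U)}\sim 1_{r(U)}$ for bisections $U$ (see \cite{BoLi,RS,ABBL}). We write $[A]$ for $[1_A]$, and $a\le b$ if $a+c=b$ for some $c$. Then $[f]\le[g]$ if and only if there are bisections $U_i$ with $f=\sum_i1_{s(U_i)}$ and $\sum_i1_{r(U_i)}\le g$. The semigroup is \emph{almost unperforated} if $(k+1)a\le kb$ implies $a\le b$, and $\cG$ is \emph{purely infinite} if $2a\le a$ for all $a$. A \emph{state} is a monoid homomorphism $\Typ(\cG)\to[0,\infty]$. It is \emph{non-trivial} if it takes a value in $(0,\infty)$.

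Suppose $X$ is compact, and let $M(\cG)$ be the set of invariant Radon probability measures. Call $g\in C(X,\Nz)$ \emph{full} if its support meets every orbit, or equivalently if $[X]\le n[g]$ for some $n$. We say that $\cG$ has \emph{comparison} if $(k+1)[f]\le k[g]$ implies $[f]\le[g]$ whenever $g$ is full. For minimal $\cG$, this is almost unperforation.

\begin{lemma}\label{lem:tarski}
\begin{enumerate}[\upshape(i)]
\item If $\Typ(\cG)$ is almost unperforated, then $\cG$ is purely infinite if and only if there is no non-trivial state.
\item Suppose $X$ is compact and $\cG$ has comparison. If $g$ is full and $\mu(f)<\mu(g)$ for all $\mu\in M(\cG)$, then $[f]\le[g]$. In particular, if $\cG$ is minimal and $M(\cG)=\emptyset$, then $\cG$ is purely infinite.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Proposition~2.1]{OPR}, we have $(k+1)a\le kb$ for some $k$ if $a\le nb$ for some $n$ and $\nu(a)<1$ for every state $\nu$ with $\nu(b)=1$. For (i), apply this to $a=2b$; the other implication is clear. For (ii), note that a state with $\nu[g]=1$ is a positive multiple of an element of $M(\cG)$.
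\end{proof}

\subsection{Towers}
A \emph{tower} of height $h$ consists of bisections $W_1,\dots,W_h$ with a common source, the \emph{base}, and pairwise disjoint ranges, the \emph{levels}. Its \emph{fibres} are the sets $\{W_1x,\dots,W_hx\}$. A \emph{tower decomposition} of a compact open set is a finite family of towers whose levels partition it. We may always subdivide a tower by partitioning its base.

Any finite list of towers can be \emph{thinned out}: Go through the list, and keep those fibres which are disjoint from all fibres kept from earlier towers. This is a clopen condition on the base point. The result is a family of disjoint towers, and every original fibre meets a kept fibre.

\begin{lemma}\label{lem:towers}
\begin{enumerate}[\upshape(i)]
\item Let $B$ be compact open. Suppose a finite family of disjoint towers in $B$ meets every orbit that meets $B$. By subdividing and adding levels, it can be turned into a tower decomposition of $B$.
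\item If $X$ is compact and all orbits are infinite, then for each $L$ there is a tower decomposition of $X$ with all heights at least $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): The rest of $B$ is a finite disjoint union of ranges of bisections $V$, each with source in the base of one tower. Subdivide the bases according to the sets $s(V)$, and add the restrictions of these bisections as levels.

(ii): By compactness, finitely many towers of height $L$ cover $X$. Thin them out and apply (i).
\end{proof}

\section{Algebraic actions}\label{sec:alg}

\subsection{The groupoid and unimodular subgroups}
Fix an algebraic action $\sigma\colon S\acts G$. It is \emph{non-automorphic} if some $\sigma_s$ is not surjective. Let $I^e$ be the inverse semigroup of partial bijections of $G$ generated by the maps $\sigma_s$, and let $I$ be generated by $I^e$ and the left translations $\tr_g$. The domains of the elements of $I^e$ form the family $\cC$ of \emph{constructible subgroups}. The groupoid $\cG_\sigma=I\ltimes\bd$ is the tight groupoid of $I$. We need only the following facts \cite[Remarks~3.9 and~3.27, Propositions~3.10 and~3.12]{BL}.
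\begin{itemize}
\item $\cC$ contains $G$ and is closed under finite intersections. The elements of $I^e$ are group isomorphisms between members of $\cC$, and they include the identity maps.
\item Every non-zero element of $I$ has the form $\tr_h\varphi\tr_{g^{-1}}$ with $\varphi\in I^e$.
\item The clopen subsets of $\bd$ correspond $I$-equivariantly to the members of the Boolean algebra $\cB$ of subsets of $G$ generated by the cosets $gC$, $C\in\cC$. We write $\bd(C)$ for the clopen set corresponding to $C$.
\end{itemize}
Thus $\Typ(\cG_\sigma)$ is generated by the classes $[A]$, $A\in\cB$, subject to additivity and to $[\phi(A)]=[A]$ for $\phi\in I$ with $A\subseteq\dom\phi$.

\begin{definition}\label{def:uni}
Let $C,D\in\cC$. A \emph{virtual embedding} $\varphi\colon C\ve D$ is an element $\varphi\in I^e$ such that $\dom\varphi$ is a finite index subgroup of $C$ and $\im\varphi\subseteq D$. Its \emph{index} is
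\[
\ind\varphi=\frac{[D:\im\varphi]}{[C:\dom\varphi]}\in(0,\infty].
\]
We call $C$ \emph{unimodular} if every virtual embedding $C\ve C$ has index $1$.
\end{definition}

The index does not change if we restrict $\varphi$ to a constructible subgroup of finite index. It follows that virtual embeddings can be composed and that the index is multiplicative. If $\ind\varphi<\infty$, then $\varphi^{-1}\colon D\ve C$ has the inverse index. So if $C$ is not unimodular, there are virtual embeddings $C\ve C$ of arbitrarily large, possibly infinite, index.

\begin{theorem}\label{thm:alg}
Let $\sigma\colon S\acts G$ be an algebraic action, and let $\fX\subseteq\bd$ be closed and invariant.
\begin{enumerate}[\upshape(i)]
\item $\Typ(\cG_\sigma|_\fX)$ is almost unperforated.
\item $\cG_\sigma|_\fX$ is purely infinite if and only if $\fX\cap\bd(C)=\emptyset$ for every unimodular $C\in\cC$.
\end{enumerate}
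In particular, $\cG_\sigma$ is purely infinite if and only if no constructible subgroup is unimodular.
\end{theorem}

\subsection{Cells}
Call a subset of $C\in\cC$ \emph{$C$-thin} if it is covered by finitely many left cosets in $C$ of constructible subgroups of infinite index in $C$. A \emph{$C$-cell} is a set $g(C\setminus L)$, where $g\in G$ and $L\in\cB$ is $C$-thin. By Neumann's lemma \cite{Neu}, a group is not a finite union of cosets of subgroups of infinite index. Hence no coset of a finite index subgroup of $C$ is $C$-thin. In particular, cells are non-empty, and we may take $g$ to lie in the cell.

\begin{lemma}\label{lem:cells}
\begin{enumerate}[\upshape(i)]
\item If $C'\in\cC$ has index $m<\infty$ in $C$, then each $C$-cell is a disjoint union of $m$ $C'$-cells.
\item Every member of $\cB$ is a finite disjoint union of cells.
\item If a $D$-cell lies in a coset of $C\in\cC$, then $D\subseteq C$.
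\item If a $D$-cell $P$ lies in the domain of $\phi=\tr_h\varphi\tr_{g^{-1}}$, then $\phi(P)$ is a $\varphi(D)$-cell.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), intersect with the cosets of $C'$. For (ii), it suffices to treat $gC\setminus\bigcup_ig_iC_i$ with $g_iC_i\subseteq gC$. Let $C'$ be the intersection of $C$ and those $C_i$ which have finite index in $C$. Each coset of $C'$ meets our set in a $C'$-cell or not at all. In (iii), translating gives $D\setminus L\subseteq C$ with $L$ $D$-thin. By Neumann's lemma, $D\cap C$ has finite index in $D$. Any other coset of it in $D$ would be $D$-thin, so $D\cap C=D$. Finally, (iv) follows from (iii), since $\varphi$ is a group isomorphism.
\end{proof}

\begin{lemma}\label{lem:states}
For each $C\in\cC$ there is a state $\nu_C$ on $\Typ(\cG_\sigma)$ whose value on every $D$-cell is
\[
w(D)=\sup\{\ind\varphi:\varphi\colon C\ve D\},\qquad\text{where }\sup\emptyset=0 .
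\]
If $C$ is unimodular, then all virtual embeddings $C\ve D$ have the same index, and $\nu_C[C]=1$.
\end{lemma}
\begin{proof}
If $C$ is unimodular and $\varphi,\psi\colon C\ve D$ with $\ind\varphi<\infty$, then $\ind(\varphi^{-1}\psi)=1$. This proves the last claim. For any $C$ and any $\theta\colon D'\ve D$, multiplicativity gives $w(D)=\ind(\theta)\,w(D')$ if $\ind\theta<\infty$. If $\ind\theta=\infty$, it gives $w(D')=0$ or $w(D)=\infty$.

Suppose a $D$-cell $D\setminus L$ is partitioned into cells $g_i(D_i\setminus L_i)$. Then $g_iD_i\subseteq D$ by Lemma~\ref{lem:cells}(iii). Let $J$ be the set of $i$ with $[D:D_i]<\infty$. The pairwise intersections of the cosets $g_iD_i$, $i\in J$, are $D$-thin, and so is the complement of their union in $D$. These sets are unions of cosets of the finite index subgroup $D\cap\bigcap_{i\in J}D_i$, so they are empty. Hence $\sum_{i\in J}1/[D:D_i]=1$, and $\sum_{i\in J}w(D_i)=w(D)$. For $i\notin J$ we have $w(D_i)=0$ or $w(D)=\infty$. Thus $\sum_iw(D_i)=w(D)$.

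By Lemma~\ref{lem:cells}(ii) and common refinement, $w$ defines a finitely additive function on $\cB$. It is $I$-invariant by Lemma~\ref{lem:cells}(iv).
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $P,P_1,\dots,P_m$ be $C$-cells.
\begin{enumerate}[\upshape(i)]
\item If there is a virtual embedding $D\ve C$ of infinite index, then $[D]+[P']\le[P]$ for some $C$-cell $P'$.
\item $m[C]+[P']\le[P]+[P_1]+\dots+[P_m]$ for some $C$-cell $P'$.
\item If $C$ is not unimodular, then $n[C]\le[P]$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): For $\varphi\colon D\ve C$, the class $[D]$ is a multiple of $[\im\varphi]$. Since the conclusion can be iterated, we may assume that $D$ is a subgroup of infinite index in $C$. We may also assume $P\subseteq C$. Choose a finite family $\cF\ni D$ of constructible subgroups of infinite index in $C$, closed under intersections, such that $C\setminus P$ lies in an \emph{$\cF$-set}. By this we mean a finite union of cosets in $C$ of members of $\cF$.

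We claim that for every $E\in\cF$ and every $\cF$-set $L$, there is $A\in\cB$ which is disjoint from $L$, lies in an $\cF$-set, and satisfies $[E]\le[A]$. We use induction on $E$ with respect to inclusion. Pick $g\in C\setminus L$. Then $gE\cap L$ is a finite union of cosets of groups $E_1,\dots,E_n\in\cF$. Each $E_j$ is a proper subgroup of $E$, because $g\notin L$. Put $A_0=gE\setminus L$. By induction, choose successively sets $A_j$ with $[E_j]\le[A_j]$, each lying in an $\cF$-set and avoiding an $\cF$-set that contains $L\cup A_0\cup\dots\cup A_{j-1}$. Then $A=\bigsqcup_jA_j$ proves the claim.

Apply the claim to $E=D$ and $L\supseteq C\setminus P$, and put $P'=P\setminus A$.

(ii): We have $[C]\le[P_i]+\sum_j[D_{ij}]$ for finitely many subgroups $D_{ij}$ of infinite index in $C$. By (i), all the $D_{ij}$ can be absorbed in $P$.

(iii): Choose $\varphi\colon C\ve C$ with $\ind\varphi\ge n+1$. If the index is infinite, iterate (i). Otherwise put $q=[C:\dom\varphi]$. Then $P$ is a disjoint union of at least $nq+1$ $(\im\varphi)$-cells. By (ii), $[P]\ge nq[\im\varphi]=nq[\dom\varphi]=n[C]$.
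\end{proof}

\subsection{Almost unperforation and pure infiniteness}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Write $D\preceq C$ if there is a virtual embedding $D\ve C$. In that case, $[D]$ is at most a multiple of $[C]$.

(i): First let $\fX=\bd$, and suppose $(k+1)a\le kb$. Write $a=\sum_i[P_i]$ and $b=\sum_j[Q_j]$, where $P_i$ is a $D_i$-cell and $Q_j$ is a $C_j$-cell. Since $\nu_{D_i}(a)>0$, we have $\nu_{D_i}(b)>0$. So $D_i\preceq C_j$ for some $j$.

Let $\cM$ be a set of representatives for the maximal equivalence classes of the preorder $\preceq$ on $\{C_j\}$. For each $i$, fix a virtual embedding $D_i\ve C(i)$ with $C(i)\in\cM$. For $C\in\cM$ put
\[
a_C=\sum_{i:\,C(i)=C}[D_i],\qquad b_C=\sum_{j:\,C\preceq C_j}[Q_j].
\]
By maximality, each $j$ occurs in at most one $b_C$. It therefore suffices to prove $a_C\le b_C$. If $C$ is not unimodular, this follows from Lemma~\ref{lem:absorb}(iii), because $a_C$ is at most a multiple of $[C]$ and one of the $Q_j$ in $b_C$ is a $C$-cell.

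Now let $C$ be unimodular. If $C\preceq C_j$, then also $C_j\preceq C$, so every virtual embedding $C\ve C_j$ has finite index. Hence $0<\nu_C(b_C)=\nu_C(b)<\infty$, and therefore
\[
\nu_C(a_C)\le\nu_C(a)<\nu_C(b_C).
\]
Write $a_C=a'+a''$, where $a'$ collects the terms for which $D_i\ve C$ has finite index. Each $D_i$ occurring in $a'$ and each $C_j$ occurring in $b_C$ receives a virtual embedding of finite index from $C$. Let $C_0$ be the intersection of the domains of these finitely many maps. By Lemma~\ref{lem:cells}, $a'=m[C_0]$ for some $m$, and $b_C$ is a sum of $m'$ classes of $C_0$-cells. As $0<\nu_C[C_0]<\infty$, the inequality above gives $m<m'$. By Lemma~\ref{lem:absorb}(ii), $a'+[P']\le b_C$ for some $C_0$-cell $P'$. The groups in $a''$ have virtual embeddings of infinite index into $C_0$. So $a''\le[P']$ by Lemma~\ref{lem:absorb}(i), and $a_C\le b_C$.

For general $\fX$, let $a\mapsto\bar a$ be the restriction map from $\Typ(\cG_\sigma)$ onto $\Typ(\cG_\sigma|_\fX)$. Bisections of the reduction are finite disjoint unions of restrictions of bisections of $\cG_\sigma$. Hence $\bar a\le\bar b$ if and only if $a\le b+c$ for some $c$ with $\bar c=0$. If $(k+1)\bar a\le k\bar b$, then $(k+1)a\le k(b+c)$ for such a $c$. So $a\le b+c$, and $\bar a\le\bar b$.

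(ii): Suppose $\overline{[C]}=0$ for every unimodular $C$. Then $\Typ(\cG_\sigma|_\fX)$ is generated by the images of $C$-cells $P$ with $C$ not unimodular. These satisfy $2[P]\le2[C]\le[P]$ by Lemma~\ref{lem:absorb}(iii).

Conversely, suppose $C$ is unimodular and $\overline{[C]}\neq0$. If a $D$-cell $P$ has $\nu_C[P]>0$, then $C\preceq D$. Since $[D]\le2[P]$ by Lemma~\ref{lem:absorb}(ii), it follows that $\overline{[P]}\neq0$. Thus $\nu_C(c)=0$ whenever $\bar c=0$. As $\nu_C[C]=1$, we cannot have $2\overline{[C]}\le\overline{[C]}$.
\end{proof}

\begin{corollary}\label{cor:BL}
If $\sigma$ is non-automorphic, then $\cG_\sigma|_\fX$ is purely infinite for every minimal closed invariant set $\fX$. The case $\fX=\bd$ is \cite[Theorem~4.22]{BL}.
\end{corollary}
\begin{proof}
Some $\sigma_s\colon G\ve G$ has index greater than $1$, so $2[G]\le[G]$ by Lemma~\ref{lem:absorb}(iii). Hence $\fX$ carries no invariant probability measure. Apply Theorem~\ref{thm:alg}(i) and Lemma~\ref{lem:tarski}(ii).
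\end{proof}

\section{Amenable groupoids}\label{sec:amen}

\subsection{Almost unperforation}
We use amenability of a Hausdorff groupoid $\cG$ in the following standard form \cite{AR}. Given $\eps>0$ and compact sets $Y\subseteq X$ and $K\subseteq\cG$, there is $0\le\xi\in C_c(\cG)$ with
\begin{equation}\label{eq:reiter}
\sum_{\gamma\in\cG_x}\xi(\gamma)=1\quad(x\in Y),\qquad
\sum_{\gamma\in\cG_{r(\eta)}}|\xi(\gamma\eta)-\xi(\gamma)|<\eps\quad(\eta\in K).
\end{equation}
Since $\cG$ is ample, we may approximate and renormalize to make $\xi$ locally constant.

\begin{theorem}\label{thm:amen}
The type semigroup of an amenable Hausdorff ample groupoid is almost unperforated. In particular, such a groupoid is purely infinite if and only if its type semigroup has no non-trivial state.
\end{theorem}

Suppose $(k+1)a\le kb$. Taking the product of $\cG$ with a finite pair groupoid affects neither amenability nor the type semigroup. So we may assume $a=[A]$ and $b=[B]$ for disjoint compact open sets $A,B\subseteq X$. Choose finitely many bisections $U_i$ with $\sum_i1_{s(U_i)}=(k+1)1_A$ and $\sum_i1_{r(U_i)}\le k1_B$.

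We view the formal disjoint union $E=\bigsqcup_iU_i$ as the edge set of a bipartite multigraph on $A\sqcup B$, where $e$ joins $s(e)$ to $r(e)$. A walk is determined by its starting point and the sequence of indices $i$ of its edges. It is non-backtracking if and only if consecutive indices differ. A pair of parallel edges counts as a cycle.

Fix $\lambda$ with $k/(k+1)<\lambda<1$. A \emph{weight} is a locally constant function $w\colon E\to[0,\infty)$ whose sum over the edges at $x$ is greater than $1$ for all $x\in A$, and less than $\lambda$ for all $x\in B$. A constant slightly larger than $1/(k+1)$ is a weight. Put $E_w=\{e:w(e)>0\}$. The next lemma does not use amenability.

\begin{lemma}\label{lem:girth}
For every $\ell$ there is a weight $w$ such that $E_w$ has no cycle of length at most $\ell$.
\end{lemma}
\begin{proof}
Assume that $E_w$ has no cycle of length less than $2m$. We shall shrink $E_w$ so as to remove the cycles of length $2m$.

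Fix a sequence of $2m$ indices in which consecutive terms differ. Let $\theta_j$ be the partial homeomorphism given by following the first $j$ of them from a point of $A$, and put $\theta=\theta_{2m}$. Let $e_1(x),\dots,e_{2m}(x)$ be the edges of the walk from $x\in\dom\theta$. The set $Z$ of fixed points of $\theta$ for which all these edges lie in $E_w$ is compact. For $x\in Z$, the points $\theta_0x,\dots,\theta_{2m-1}x$ are distinct, since there are no shorter cycles. So $Z$ is covered by finitely many compact open sets $V\subseteq\dom\theta$ for which $\theta_0V,\dots,\theta_{2m-1}V$ are pairwise disjoint. By considering endpoints in $B$, we see that the maps $e_j\colon V\to E$ are homeomorphisms onto pairwise disjoint clopen sets.

There are finitely many sequences and sets $V$. We treat them one at a time, and write $w$ for the current weight. Discard from $V$ the clopen set of points $x$ for which some $e_j(x)$ already has weight $0$. Regard $\theta$ as a map $V\to\theta V$, and put $c(x)=\min_{j\text{ odd}}w(e_j(x))$ for $x\in V$. For $n\ge0$, let
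\[
c_n(x)=\min_{|j|\le n}c(\theta^jx)
\]
if all these points are defined and lie in $V$, and let $c_n(x)=0$ otherwise. The function $f=\frac1N\sum_{n=0}^{N-1}c_n$ is locally constant and vanishes outside $V$. On $V$ we have $0\le f\le c$, with $f=c$ at the fixed points of $\theta$. For $x\in V$ we have $c_{n+1}(x)\le c_n(\theta x)$ and $c_{n+1}(\theta x)\le c_n(x)$, so $|f(\theta x)-f(x)|\le\|c\|_\infty/N$. Also $f\le\|c\|_\infty/N$ on $V\setminus\theta V$.

Now add $(-1)^jf(x)$ to the weight of $e_j(x)$, for all $x\in V$ and all $j$. The new function is non-negative, and its support is contained in the old one. The changes cancel at the intermediate vertices of each walk. So the sum at a vertex $y$ changes by $f(\theta^{-1}y)-f(y)$, where the first term is $0$ if $y\notin\theta V$. This is at most $\|c\|_\infty/N$ in absolute value. For large $N$, the new function is therefore a weight. Every cycle with the given index sequence that starts in $V$ has lost an edge.
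\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amen}]
Put $\eps=(1-\lambda)/2$. Choose a locally constant $\xi$ as in \eqref{eq:reiter}, for $Y=A\cup B$ and $K=\bigcup_iU_i$. Choose $R$ such that the support of $\xi$ is covered by $R$ bisections. Only now choose a weight $w$ such that $E_w$ has no cycle of length at most $2R+2$. All edges and walks below are in $E_w$.

We first transfer $\xi$ to this graph. For $z\in X$, make $\{\gamma\in\cG^z:s(\gamma)\in Y\}$ into a graph by joining $\gamma$ to $\gamma e$ for each $e\in E_w$ with $r(e)=s(\gamma)$. The source map is a covering map from this graph to $E_w$. For $t>0$, at most $R$ of its vertices satisfy $\xi>t$. If $\xi(\gamma)>t$, take the connected component of $\gamma$ in the subgraph induced on these vertices. Let $u(\gamma,t)$ be the image under $s$ of the uniform probability measure on that component. For $x\in Y$ define
\[
p_x=\sum_{\gamma\in\cG_x}\int_0^{\xi(\gamma)}u(\gamma,t)\,dt .
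\]
This is a probability measure on the ball of radius $R$ about $x$. If $e\in E_w$ and $t<\min\{\xi(\gamma),\xi(\gamma e)\}$, then $u(\gamma,t)=u(\gamma e,t)$. Hence \eqref{eq:reiter} gives
\begin{equation}\label{eq:close}
\|p_{s(e)}-p_{r(e)}\|_1<\eps\qquad(e\in E_w).
\end{equation}

For an edge $e$ at $x$, let $\Br(x,e)$ be the set of endpoints of non-backtracking walks from $x$ which begin with $e$ and have length at most $R+1$. Since there are no short cycles, the branches at $x$ are pairwise disjoint. Put $\pi(e)=p_{s(e)}(\Br(s(e),e))$.

The function $\pi$ is locally constant on $E_w$. Indeed, the points in the ball of radius $R$ about $x$ correspond bijectively to the index sequences of non-backtracking walks from $x$ of length at most $R$. The set of these sequences is locally constant in $x$. So are the values of $\xi$ along the lifts of these walks which start at the finitely many $\gamma\in\cG_x$ with $\xi(\gamma)>0$. These data determine $\pi$.

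At each $x\in A$, the values $\pi(e)$ sum to at most $1$, while the weights sum to more than $1$. So we can select the edge $e$ at $x$ of least index with $\pi(e)<w(e)$. The selected edges form a clopen subset of $E_w$.

Let $e$ be the edge selected by $x$, and put $y=r(e)$. The ball of radius $R$ about $x$ lies in $\Br(x,e)\cup\Br(y,e)$. By \eqref{eq:close},
\[
p_y(\Br(y,e))>1-\pi(e)-\eps>1-w(e)-\eps .
\]
If two selected edges $e\neq e'$ had the same range $y$, adding these inequalities would give
\[
1>2-w(e)-w(e')-2\eps>2-\lambda-2\eps=1 .
\]
So the selected edges have distinct ranges, and $[A]\le[B]$. The last assertion of the theorem is Lemma~\ref{lem:tarski}(i).
\end{proof}

\subsection{A characterization of amenable groups}

\begin{theorem}\label{thm:converse}
A countable group $\Gamma$ is amenable if and only if $\Typ(\Gamma\ltimes X)$ is almost unperforated for every action of $\Gamma$ on the Cantor set $X$. If $\Gamma$ is not amenable, then some such action has clopen sets $A,B$ with $3[A]\le2[B]$ and $[A]\not\le[B]$.
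\end{theorem}

We work with multigraphs whose edges have colours $1,2,3$, and whose half-edges are labelled by elements of $\Gamma$. The half-edges are the edges of the barycentric subdivision. The \emph{value} of a walk in the subdivision is the product of its labels, where a label is inverted if we pass from a midpoint to a vertex.

\begin{lemma}\label{lem:ID}
Let $\Gamma$ be non-amenable. There is a finite set $\Sigma\subseteq\Gamma$ such that, for every finite $F\subseteq\Gamma$, there are $m\ge1$ and a non-empty finite coloured multigraph $H$, labelled by $\Sigma$, with these properties.
\begin{enumerate}[\upshape(a)]
\item Every vertex meets an edge of each colour.
\item Every set containing at least a third of the vertices spans an edge of each colour.
\item A non-backtracking walk of length $n\le10m$ in the subdivision has value different from $1$ if $n\ge1$, and value outside $F$ if $n\ge m$.
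\end{enumerate}
\end{lemma}
\begin{proof}
We use Erd\H{o}s's deletion method \cite{Erd}. Put $d=200$, and consider the random graph on $N$ vertices with edge probability $d/N$. The expected number of independent sets of size $\lceil N/10\rceil$ is at most $2^Ne^{-N+O(1)}$, which tends to $0$.

By Kesten's theorem \cite{Kes}, $\Gamma$ carries a finitely supported symmetric probability measure of spectral radius less than $1$. A suitable convolution power $\mu$ of it satisfies $\mu^{*n}(g)\le(2400d)^{-n}$ for all $g$ and all $n\ge1$. Let $\Sigma$ be the support of $\mu$. Given $F$, choose $m$ with $|F|\sum_{n\ge m}100^{-n}\le1/200$.

Take three independent random graphs as above on the same vertices, one for each colour, and label the half-edges independently according to $\mu$. The expected number of cycles with at most $10m$ edges is bounded in $N$. Call a non-backtracking walk in the subdivision \emph{simple} if the edges that it uses, wholly or partly, form a path. The expected number of simple walks of length $n$ is at most $4N\sum_{j=1}^n(3d)^j\le N(24d)^n$. The value of each has law $\mu^{*n}$. So the expected number of simple walks violating (c) is at most $N(1/99+1/200)<N/50$.

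For large $N$ there is thus an outcome in which no colour has an independent set of size at least $N/10$, there are at most $N/10$ such cycles, and there are at most $N/10$ such walks. Destroy each of these cycles and walks by deleting one vertex. Now (c) holds.

Next, repeatedly delete any vertex that misses a colour. The vertices deleted for missing colour $i$ form an independent set in that colour, so this removes at most $3N/10$ vertices. At least $N/2$ vertices remain. They satisfy (a), and (b) holds since $N/6>N/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
One direction is Theorem~\ref{thm:amen}. Let $\Gamma$ be non-amenable, and take $\Sigma$ from Lemma~\ref{lem:ID}. In a \emph{configuration}, each $g\in\Gamma$ is blank, or a $B$-point, or an $A$-point carrying a triple $(s_1,s_2,s_3)\in\Sigma^3$. We require that each $gs_i$ is a $B$-point, and that every $B$-point arises from at most two pairs $(g,i)$. The configurations form a subshift under left translation. Let $A$ and $B$ be the clopen sets on which $1$ is an $A$-point and a $B$-point, respectively. Then $3[A]\le2[B]$. It suffices to show $[A]\not\le[B]$, since this persists in the product with a trivial action on the Cantor set.

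Suppose $[A]\le[B]$. Then there are a finite set $F\subseteq\Gamma$ and an equivariant rule which, in every configuration, maps the $A$-points injectively to $B$-points, such that the image of $g$ lies in $gF$ and depends only on the configuration on $gF$. Choose $m$ and $H$ for this $F$.

Let $\Tz$ be the $3$-regular tree with a proper edge colouring by $1,2,3$. Let $h\colon\Tz\to H$ be a colour-preserving homomorphism. Pulling back labels, we obtain (c) for $\Tz$. We now measure distances in the subdivision. For a vertex $v$, send each point in the ball of radius $4m+1$ about $v$ to the value of the path from $v$ to it. This map is injective by (c). Declare the images of vertices to be $A$-points with their three labels, the images of midpoints to be $B$-points, and all else blank. This is a configuration $x_v$. By (c), the rule sends $1$ to the image of the midpoint of an edge $\phi(v)$ at distance less than $m$ from $v$.

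If $u$ is at distance less than $2m$ from $v$, then $x_u$ agrees on $F$ with the corresponding translate of $x_v$. Indeed, by (c), only points at distance less than $m$ from $u$ contribute to either. Hence $\phi$ is an injection from the vertices to the edges of $\Tz$.

Send one unit of flow along the path from each vertex $u$ to the midpoint of $\phi(u)$. Let $c(v,e)\in\Zz$ be the net flow from $v$ to the midpoint of an incident edge $e$. Then $\sum_ec(v,e)=1$ for each $v$, and $c(v,e)+c(v',e)\le1$ if $e$ joins $v$ and $v'$. Let $v$ \emph{select} the edge of least colour with $c(v,e)\ge1$. No edge is selected by both of its ends. Moreover, the selected colour is a function of the restriction of $h$ to a ball of fixed radius about $v$, and this function is the same for all $v$.

We finish with Marks's argument \cite{Marks,BCG}. For a vertex $x$ of $H$ and a colour $i$, two players construct $h$ on a large ball about a root $o$, starting from $h(o)=x$. In round $n$, Alice defines $h$ on the vertices of level $n$ in the branch of colour $i$. Then Bob defines it on the other vertices of level $n$. Moves exist by (a). Bob wins if $o$ selects colour $i$. The game is finite, so one player has a winning strategy.

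If Alice had one for all three colours, we could play these strategies against each other, and $o$ would select no colour. So Bob wins for each $x$ and some $i$. By (b), there is an edge $xy$ of some colour $i$ such that Bob wins for both $(x,i)$ and $(y,i)$. Map the ends of an edge of colour $i$ in $\Tz$ to $x$ and $y$, and let the two strategies build the two halves of $\Tz$. The moves of each in round $n$ serve as Alice's moves against the other in round $n+1$. Then both ends select this edge, a contradiction.
\end{proof}

\section{Commensurated subgroupoids}\label{sec:comm}

In this section, $X$ is compact, and all subgroupoids are open and contain $X$.

\begin{definition}
A subgroupoid $\cN\subseteq\cG$ is \emph{commensurated} if, for every bisection $U$ of $\cG$, there is $c\in\Nz$ such that each set $U\cN_x$, $x\in X$, is covered by at most $c$ cosets $\cN\gamma$.
\end{definition}

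The kernel of a continuous homomorphism to a discrete group is commensurated. So is $N\ltimes X\subseteq\Gamma\ltimes X$ if the subgroup $N$ is commensurated, that is, if $[N:N\cap g^{-1}Ng]<\infty$ for all $g\in\Gamma$.

\begin{theorem}\label{thm:comm}
Let $\cN\subseteq\cH\subseteq\cG$. Suppose that $\cN$ is commensurated in $\cG$ and has only infinite orbits. If $\cH$ has comparison, then so does $\cG$. In particular, $\cG$ has comparison if $\cN$ is Hausdorff and amenable.
\end{theorem}

We need two lemmas, both under the stated assumptions on $\cN$.

\begin{lemma}\label{lem:adapted}
Given bisections $U_1,\dots,U_n$ of $\cG$, there is $c$ with the following property. For every $L$, there is a decomposition of $X$ into $\cN$-towers of height at least $L$, and a division of the levels of each tower into at most $c$ classes, such that for each class and each $i$ one of the following holds:
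\begin{itemize}
\item all levels in the class are disjoint from $s(U_i)$;
\item all levels in the class lie in $s(U_i)$, and $U_iW_aW_b^{-1}U_i^{-1}\subseteq\cN$ for any two of them, $r(W_a)$ and $r(W_b)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $c_i$ be the constant for $U_i$, and put $c=\prod_i(c_i+1)$. Start with a decomposition from Lemma~\ref{lem:towers}(ii). Let $x$ be a base point of a tower $W_1,\dots,W_h$, and let $\eta_a\in W_a$ have source $x$. Put $a$ and $b$ in the same class if, for every $i$, the products $U_i\eta_a$ and $U_i\eta_b$ are both empty or are arrows in the same coset. There are at most $c$ classes. The required conditions hold over $x$. As $s(U_i)$ is clopen and $\cN$ is open, they hold over a neighbourhood of $x$. Subdivide the base accordingly.
\end{proof}

\begin{lemma}\label{lem:fat}
If $g\in C(X,\Nz)$ is full for $\cG$, then $[g]=[g']$ in $\Typ(\cG)$ for some $g'$ which is full for $\cN$.
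\end{lemma}
\begin{proof}
Let $Y$ be the support of $g$. Choose bisections $V_1,\dots,V_n$ whose sources partition $X$ and whose ranges lie in $Y$. For $y,y'\in Y$, write $y\approx y'$ if, for every $j$, either neither point lies in $r(V_j)$, or both do and $V_j^{-1}y$, $V_j^{-1}y'$ are in the same $\cN$-orbit. This is an equivalence relation.

Apply Lemma~\ref{lem:adapted} to all the bisections $V_j^{-1}V_i$, with $L=cn$. In each tower, choose $n$ levels from a single class. They lie in a single set $s(V_i)$, and $V_i$ carries them to a $\cG$-tower of height $n$ in $Y$. Each fibre of these new towers lies in one $\approx$-class. They also have the following property:
\[
\text{for each $\cN$-orbit $O$ there are an index $i$ and a fibre $F\subseteq r(V_i)$ with $V_i^{-1}F\subseteq O$.}
\]
Thin out the new towers. Every fibre meets a kept fibre, and so lies in the same $\approx$-class. Hence the kept fibres still have the displayed property.

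Let $Y_j$ be the intersection of $r(V_j)$ with the union of the $j$-th levels of the kept towers. The sets $Y_j$ are disjoint clopen subsets of $Y$, and $\bigcup_jV_j^{-1}Y_j$ meets every $\cN$-orbit. Take $g'=g-\sum_j1_{Y_j}+\sum_j1_{V_j^{-1}Y_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Suppose $(k+1)[f]\le k[g]$ in $\Typ(\cG)$, with $g$ full. By Lemma~\ref{lem:fat}, we may assume that $g$ is full for $\cN$, and hence for $\cH$. So there is $\delta>0$ with $\mu(g)\ge\delta$ for all $\mu\in M(\cH)$. Choose bisections $U_1,\dots,U_n$ with $(k+1)f=\sum_i1_{s(U_i)}$ and $\sum_i1_{r(U_i)}\le kg$. Apply Lemma~\ref{lem:adapted} to $U_1^{-1},\dots,U_n^{-1}$, with $L$ so large that $(nc+1)/L<\delta/(k+1)$.

Fix $i$. From each class of $q$ levels lying in $r(U_i)$, choose $\lceil q/(k+1)\rceil$ levels. Let $B_i$ be the union of the chosen levels, and put $A_i=U_i^{-1}B_i$. Every $\mu\in M(\cH)$ is $\cN$-invariant. So the levels of a tower have equal measure, and so do the images under $U_i^{-1}$ of the levels in one class. Therefore
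\[
\mu(A_i)\ge\frac{\mu(s(U_i))}{k+1},\qquad\mu(B_i)\le\frac{\mu(r(U_i))}{k+1}+\frac cL .
\]
Let $D$ consist of one level from each tower. Then $1_D$ is full for $\cH$, and $0<\mu(D)\le1/L$. Put $f_1=1_D+\sum_i1_{A_i}$ and $f_2=1_D+\sum_i1_{B_i}$. For all $\mu\in M(\cH)$,
\[
\mu(f)<\mu(f_1),\qquad\mu(f_2)\le\frac k{k+1}\mu(g)+\frac{nc+1}L<\mu(g).
\]
By Lemma~\ref{lem:tarski}(ii), $[f]\le[f_1]$ and $[f_2]\le[g]$ in $\Typ(\cH)$, and hence in $\Typ(\cG)$. Since $[f_1]=[f_2]$ in $\Typ(\cG)$, we get $[f]\le[g]$. For the last assertion, take $\cH=\cN$ and use Theorem~\ref{thm:amen}.
\end{proof}

\section{Free actions of free groups}\label{sec:free}

\begin{theorem}\label{thm:free}
\begin{enumerate}[\upshape(i)]
\item Let $\cG$ be a minimal ample groupoid whose unit space $X$ is a Cantor set. There is a free minimal action $\Fz_\infty\acts X$ such that $[f]\mapsto[f]$ is an isomorphism $\Typ(\Fz_\infty\ltimes X)\cong\Typ(\cG)$.
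\item Let $\Gamma$ contain $\Fz_n$ with finite index, where $2\le n<\infty$. Then $\Gamma$ has a free minimal Cantor action without invariant probability measures which is not purely infinite. It also has one with an invariant probability measure and without comparison.
\end{enumerate}
\end{theorem}

Fix $\cG$ as in (i) and a metric on $X$. Let $\sH$ be the group of homeomorphisms $h$ of $X$ with $[hA]=[A]$ in $\Typ(\cG)$ for all clopen $A$. It is closed in the homeomorphism group, and hence Polish. For a finite clopen partition $\cQ$, let $\sH_\cQ$ be the subgroup preserving each member of $\cQ$. These subgroups form a neighbourhood basis at the identity. A bisection with disjoint source and range defines an involution in $\sH$, which we call a \emph{swap}.

The first lemma is a version of the Vershik construction \cite{HPS}.

\begin{lemma}\label{lem:vershik}
The group $\sH$ contains a minimal homeomorphism.
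\end{lemma}
\begin{proof}
We construct tower decompositions $\cT_n$ of $X$ with ordered levels, starting from the single level $X$. Let $B_n$ and $R_n$ be the unions of the bottom and top levels, and let $t_n\colon X\setminus R_n\to X\setminus B_n$ move each point up one level.

Given $\cT_n$, partition $B_n$ into non-empty clopen sets $Q_1,\dots,Q_r$, with $r\ge2$, each lying in one tower. Choose them so small that all levels of the column of $\cT_n$ over $Q_j$ have diameter less than $1/n$. By minimality, there is a tower with one level in each $Q_j$. By Lemma~\ref{lem:towers}(i), $B_n$ therefore has a tower decomposition in which every tower has a level in each $Q_j$. Subdivide so that every level lies in some $Q_j$. Order each tower so that it starts in $Q_1$ and ends in $Q_2$. Replacing each level by the column of $\cT_n$ over it gives $\cT_{n+1}$.

Then $t_{n+1}$ extends $t_n$. The sets $B_{n+1}\subseteq B_n$ and $R_{n+1}\subseteq R_n$ have diameter less than $1/n$, as do all levels of $\cT_{n+1}$. Every fibre of $\cT_{n+1}$ is $1/n$-dense in $X$.

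Let $t$ extend all the $t_n$ and map the point $\bigcap_nR_n$ to the point $\bigcap_nB_n$. It is a bijection with $tR_n=B_n$, so it is a homeomorphism. Each orbit contains a fibre of every $\cT_n$, so $t$ is minimal. For large $n$, a given clopen set $A$ either contains $R_n$ or is disjoint from it. Since $[R_n]=[B_n]$ and $t_n$ is induced by a bisection, $[tA]=[A]$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $t\in\sH$ be minimal and $1\le k\le\infty$. The tuples $(g_j)\in\sH^k$ for which $t$ and the $g_j$ define a free action of $\Fz_{k+1}$ form a dense $G_\delta$ set.
\end{lemma}
\begin{proof}
The case $k=\infty$ follows from the finite case, so let $k<\infty$. Let $\cU_n$ be the open set of tuples for which no non-trivial reduced word of length at most $n$ in $t,g_1,\dots,g_k$ has a fixed point. Equivalently, the Schreier graph on $X$ has no cycle of length at most $n$, where loops and double edges count as cycles. By Baire's theorem, it suffices to show that $\cU_n$ is dense in $\cU_{n-1}$.

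Let $(g_j)\in\cU_{n-1}$. There is a clopen partition each of whose members is moved off itself by every non-trivial reduced word of length less than $n$. This is an open condition on the tuple. So for every sufficiently fine refinement $\cQ$, the following holds for all tuples in $\cV=\prod_j\sH_\cQ\,g_j$:
\begin{equation}\label{eq:off}
vQ\cap Q=\emptyset\quad\text{for all $Q\in\cQ$ and all reduced words $v$ with $0<|v|<n$.}
\end{equation}
We shall find an element of $\cU_n$ in $\cV$.

Let $N$ be greater than twice the number of words of length $n$. By minimality and compactness, $X$ is covered by finitely many clopen sets $W$ of the following kind: There are $Q\in\cQ$ and bisections $U_1,\dots,U_N$ with source $W$ such that $W,U_1W,\dots,U_NW$ are disjoint subsets of $Q$.

For each pair $(j,W)$ in turn, we modify the current tuple as follows. For $x\in W$, choose $i=i(x)$ such that $wx\neq U_ix$ and $wU_ix\neq x$ for all words $w$ of length $n$. Each word excludes at most two values of $i$, and the conditions are open. So we can take $i(x)$ to be locally constant. Let $\tau\in\sH_\cQ$ be the swap exchanging $x$ and $U_{i(x)}x$ for $x\in W$. Then
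\begin{equation}\label{eq:avoid}
\tau y\neq wy\quad\text{for all $y$ moved by $\tau$ and all words $w$ of length $n$.}
\end{equation}
Replace $g_j$ by $\tau g_j$. The tuple stays in $\cV$, and the only new edges are the $g_j$-edges ending at points moved by $\tau$.

Suppose a cycle of length $n$ contains a new edge, ending at $y\in Q$. By \eqref{eq:off}, its other vertices lie outside $Q$, so its other edges are old. Traversing the cycle from $y$, with the new edge last, gives $y=\tau wy$ for a word $w$ of length $n$ in the old generators. This contradicts \eqref{eq:avoid}. So every cycle of length $n$ in the new graph was already present, and contains no $g_j$-edge ending in $W$.

After all steps, a cycle of length $n$ can contain only $t$-edges. As $t$ has no periodic points, there is no such cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
(i): Take $t$ from Lemma~\ref{lem:vershik}. The dense sequences form a dense $G_\delta$ set in $\sH^\infty$. So by Lemma~\ref{lem:generic}, there is a dense sequence $(g_j)$ which together with $t$ defines a free action of $\Fz_\infty$. This action is minimal because $t$ is. By the definition of $\sH$, the map $\Typ(\Fz_\infty\ltimes X)\to\Typ(\cG)$ is well-defined and surjective.

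For injectivity, we must show that $[s(U)]=[r(U)]$ in $\Typ(\Fz_\infty\ltimes X)$ for each bisection $U$ of $\cG$. If $s(U)$ and $r(U)$ are disjoint, a swap maps one onto the other, and by density so does some $g_j$. Since all orbits are infinite, any bisection is a finite disjoint union of products of two bisections of this kind.

(ii): By \cite{BP}, there are minimal Cantor actions whose type semigroups are not almost unperforated, one with and one without an invariant probability measure. Apply (i) to either of them. The resulting action of $\Fz_\infty$ has the same invariant measures as the original one, and there are functions $f,g$ with $(m+1)[f]\le m[g]$ for some $m$ and $[f]\not\le[g]$.

Restrict to $\Fz_k=\langle t,g_1,\dots,g_{k-1}\rangle$. The restricted action is free and minimal, and it still has $[f]\not\le[g]$. For large $k$, it also has $(m+1)[f]\le m[g]$, since this relation involves finitely many group elements. If $\Fz_\infty$ has no invariant probability measure, then by weak* compactness neither has $\Fz_k$ for large $k$.

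Choose such a $k$ with $k-1$ divisible by $n-1$. Then $\Fz_k$ embeds with finite index in $\Fz_n$, and hence in $\Gamma$. The induced action of $\Gamma$ on the Cantor set $\Gamma\times_{\Fz_k}X$ is free and minimal. Its groupoid is the product of $\Fz_k\ltimes X$ with a finite pair groupoid. So it has the same type semigroup, and it has an invariant probability measure if and only if $\Fz_k\ltimes X$ has one. This type semigroup is not almost unperforated. In particular, the action is not purely infinite, as otherwise $[f]\le m[g]\le[g]$.
\end{proof}

\section{Examples}

\subsection{Actions from rings}

\begin{example}
Let $\cR$ be a unital ring whose additive group is torsion-free and contains no copy of $\Qz$, such as the integral group ring of an arbitrary group. Let $\sigma$ be the action of the left regular elements on $\cR$ by multiplication. A non-zero constructible subgroup $C$ is not divisible, so multiplication by some positive integer is a virtual embedding $C\ve C$ of index greater than $1$. Thus only $\{0\}$ can be unimodular.

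By Theorem~\ref{thm:alg}, $\cG_\sigma$ is purely infinite if and only if $\{0\}$ is not constructible. If $\{0\}$ is constructible, then $\bd(\{0\})$ is an isolated point, and the reduction to the complement of its orbit is purely infinite. The ring need not be commutative or of finite rank.
\end{example}

\subsection{Actions of non-amenable groups}

\begin{corollary}\label{cor:groups}
Let a countable group $\Gamma$ act on the Cantor set. The action has comparison in each of the following cases.
\begin{enumerate}[\upshape(i)]
\item The action is minimal and topologically free, and $\Gamma$ has an infinite amenable normal subgroup.
\item The action is free, and there are subgroups $N_0\le\dots\le N_r=\Gamma$, each commensurated in the next, with $N_0$ infinite and amenable.
\item The action is free, and $\Gamma=\Gamma_1\times\Gamma_2$, where $\Gamma_1$ is infinite and $\Gamma_2$ has an infinite amenable subgroup.
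\end{enumerate}
If such an action is minimal and has no invariant probability measure, then it is purely infinite.
\end{corollary}
\begin{proof}
(i): Let $N$ be the normal subgroup. The points whose $N$-orbit has at most $m$ elements form a closed $\Gamma$-invariant set. It misses the points with trivial stabilizer, so it is empty. Hence Theorem~\ref{thm:comm} applies.

(ii): Apply Theorem~\ref{thm:comm} repeatedly.

(iii): Let $\Lambda\le\Gamma_2$ be infinite and amenable. By (ii), the action of $\Gamma_1\times\Lambda$ has comparison. Apply Theorem~\ref{thm:comm} to the subgroupoids given by $\Gamma_1\le\Gamma_1\times\Lambda\le\Gamma$.

The last claim is Lemma~\ref{lem:tarski}(ii).
\end{proof}

Thus Question~\ref{q:main} has a positive answer for all free actions of $\Fz_2\times\Zz$, $\Fz_2\times\Fz_2$, $\Zz^2\rtimes\mathrm{SL}_2(\Zz)$, braid groups and Baumslag--Solitar groups, whether or not the action is amenable. By Theorem~\ref{thm:free}, it has a negative answer for free actions of $\Fz_2$ and $\mathrm{SL}_2(\Zz)$.

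The actions in Theorem~\ref{thm:converse} are neither free nor minimal, and Corollary~\ref{cor:groups} shows that amenability is not the dividing line for free minimal actions. We leave the following open.

\begin{question}\label{q:open}
Which countable groups have comparison for all their free minimal Cantor actions? Does any non-elementary hyperbolic group have this property?
\end{question}

\end{document}
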